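\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clry}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deft}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\begin{document}
\title[Rough magnetic Schr\"odinger operators and local data]{Determining a rough
magnetic Schr\"odinger operator from Cauchy data on an arbitrary open set}
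\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that Cauchy data supported and measured on an arbitrary nonempty open
subset of the boundary determine a magnetic Schr\"odinger operator up to gauge,
when the magnetic potential is in $L^{2n}$ and the electric potential is in
$L^{2n/3}$. The domain is Lipschitz, of any dimension $n\geq2$ and of any
topology, and no spectral assumption is made. The result holds for complex matrix
coefficients and for any given smooth Riemannian metric. We continue a mixed
Green kernel towards the diagonal, as in recent work on smooth coefficients, and
control its singularity by an energy estimate in a negatively curved conformal
metric.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\geq2$, be a bounded connected open set with Lipschitz
boundary, and consider the operator
\[
 \cL_{A,q}=\sum_{j=1}^n(-i\p_j+A_j)^2+q,\qquad
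 A\in L^{2n}(\Omega;\C^n),\quad q\in L^{2n/3}(\Omega;\C).
\]
It is defined by the bilinear form
\begin{equation}\label{form}
 \fa_{A,q}(u,v)=\int_\Omega(\nabla v-ivA)\cdot(\nabla u+iAu)+vqu,
\end{equation}
which is bounded on $H^1(\Omega)$. Given a nonempty open set
$\Gamma\subset\p\Omega$, we denote by $\mathcal C^\Gamma_{A,q}$ the set of pairs
\[
 \big(u|_{\p\Omega},\,(\p_\nu+iA\cdot\nu)u|_\Gamma\big),
\]
where $u\in H^1(\Omega)$ solves $\cL_{A,q}u=0$ and
$\supp(u|_{\p\Omega})\subset\Gamma$. The second component is the functional
$v|_{\p\Omega}\mapsto\fa_{A,q}(u,v)$ on traces supported in $\Gamma$. If $0$ is
not a Dirichlet eigenvalue, which we do not assume, $\mathcal C^\Gamma_{A,q}$ is
the graph of the local Dirichlet to Neumann map. Conjugating the operator by a
nonvanishing function equal to $1$ on $\Gamma$ changes $A$ and leaves these data
unchanged. The inverse problem asks whether this is the only ambiguity.

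For $\Gamma=\p\Omega$ and $n\geq3$, the magnetic field $dA$ and the potential $q$
were recovered by Sun \cite{Su} under a smallness condition, by Nakamura, Sun and
Uhlmann \cite{NSU} for smooth coefficients, and by Krupchyk and Uhlmann \cite{KU}
for bounded ones. In dimension three, Haberman \cite{Ha} treated magnetic
potentials which are small in $W^{s,3}$, $s>0$.

Our starting point is the partial data theorem of Dos Santos Ferreira, Kenig,
Sj\"ostrand and Uhlmann \cite{DKSU}, which builds on \cite{KSU}. There $\Omega$
is smooth and simply connected, $A$ is real and $\mathcal C^2$, $q$ is bounded,
and $0$ is not an eigenvalue. All Dirichlet data are used, and the Neumann data
are measured near the front face $\{x\in\p\Omega:(x-x_0)\cdot\nu\leq0\}$, where
$x_0$ lies outside the closed convex hull of $\Omega$. Chung \cite{Ch} restricted
the Dirichlet data to a neighborhood of the back face. The regularity of $A$ was
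lowered to H\"older continuity by Knudsen and Salo \cite{KS}, and to
$W^{1,n}\cap L^\infty$ by Selim \cite{Se}, who points to $A\in L^\infty$ as the
next problem. Arbitrary sets $\Gamma$ could be handled in the plane \cite{IUY},
for coefficients known near the boundary \cite{KLU}, and for the linearized
problem \cite{DKSU2}; see also \cite{UW}.

For smooth coefficients the situation changed in 2026. Two preprints of OpenAI
show that, for $n\geq3$, data on an arbitrary patch determine a smooth metric
\cite{O1}, and a smooth metric together with a smooth unitary connection of rank
two \cite{O2}. By a method of the same kind, Chen, Jiang, Liu and Tao \cite{CJLT}
recover a smooth real potential from full data on any given manifold. Here we
treat an arbitrary patch and coefficients which may be discontinuous and
unbounded.

\begin{thm}\label{thm:main}
Let $\Omega$ be as above, let $\Gamma\subset\p\Omega$ be any nonempty open set,
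and let $A_1,A_2\in L^{2n}(\Omega;\C^n)$ and $q_1,q_2\in L^{2n/3}(\Omega;\C)$.
Then $\mathcal C^\Gamma_{A_1,q_1}=\mathcal C^\Gamma_{A_2,q_2}$ if and only if
there is a function $F\in W^{1,2n}(\Omega)$, without zeros in $\bar\Omega$, such
that
\[
 F|_\Gamma=1,\qquad A_2=A_1-iF^{-1}\nabla F,\qquad q_2=q_1.
\]
In particular, the local Cauchy data determine $dA$ and $q$.
\end{thm}

\begin{rem}
If Dirichlet data are prescribed on an open set $\Gamma_D$ and Neumann data are
measured on an open set $\Gamma_N$, the theorem applies as soon as
$\Gamma_D\cap\Gamma_N\neq\varnothing$. Thus it contains the main theorem of
\cite{DKSU}. As far as we know, it is new for unbounded $A$ and $n\geq3$ even
with full data.

The overlap cannot be dropped, as is known from \cite{DKN}. For a simple example
of this type, take $\Omega=(0,1)^n$, $A_1=A_2=0$, $q_1=q(x_1)\geq0$ and
$q_2=q(1-x_1)$, and let $\Gamma_D,\Gamma_N$ be the faces $x_1=0$ and $x_1=1$.
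After separation of variables, the data are the numbers $a'(1)$, where
$a''=(q_j+\mu)a$, $a(0)=1$, $a(1)=0$, and $\mu$ is a transversal eigenvalue. By
constancy of the Wronskian, they are the same for $j=1,2$.
\end{rem}

We prove a more general statement. Let $(M,g)$ be a smooth Riemannian manifold
without boundary, of dimension $n\geq2$, and let $\Omega\Subset M$ be a connected
Lipschitz domain. Let $A$ be a $1$-form of class $L^{2n}$ on $\Omega$ with values
in the complex $N\times N$ matrices. Let $q$ be a matrix with entries in the dual
of $W^{1,2n/(2n-1)}(\Omega)$. This space contains $L^{2n/3}(\Omega)$, and we
regard its elements as distributions of class $W^{-1,2n}$ on $M$, supported in
$\bar\Omega$. The form \eqref{form} and the Cauchy data keep their meaning, with
$u$ a column and $v$ a row.

\begin{thm}\label{thm:general}
For two such pairs $(A_j,q_j)$ and any nonempty open set
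$\Gamma\subset\p\Omega$, one has
$\mathcal C^\Gamma_{A_1,q_1}=\mathcal C^\Gamma_{A_2,q_2}$ if and only if there is
a matrix function $F\in W^{1,2n}(\Omega)$, invertible on $\bar\Omega$ and equal
to $I$ on $\Gamma$, such that
\begin{equation}\label{gauge}
 dF=iFA_2-iA_1F,\qquad q_1F=Fq_2.
\end{equation}
The second equality is one of distributions on
$M\setminus(\p\Omega\setminus\Gamma)$.
\end{thm}

\begin{clry}\label{cor}
On a bounded connected Lipschitz domain in $\R^n$, a uniformly positive
conductivity $\gamma\in W^{1,2n}(\Omega)$ is determined by the local Dirichlet to
Neumann map of $\operatorname{div}(\gamma\nabla u)=0$ on any nonempty open subset
of the boundary.
\end{clry}

\begin{rem}
We do not reach the scale invariant classes $A\in L^n$, $q\in L^{n/2}$. The
exponent $2n$ comes from the embedding $W^{1,1}\subset L^{n/(n-1)}$, which is
used in Proposition \ref{prop:carleman} and Lemma \ref{lem:energy}. Also, the
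metric is given here, whereas it is an unknown in \cite{O1,O2}.
\end{rem}

The general scheme is that of \cite{O1,O2,CJLT}. From the two Green functions one
forms a kernel $K(x,y)$ which solves the first equation in $x$ and the second in
$y$. One continues it across hypersurfaces of the product which collapse onto the
diagonal, and uses it to transfer solutions of one equation to the other.
Sections \ref{sec:two} and \ref{sec:green} adapt this scheme to rough
coefficients.

The new ingredient is the bound on $K$ near the diagonal, in Section
\ref{sec:diag}. In the papers just cited, such a bound comes from differentiating
the flux of $K$ through moving spheres and expanding in spherical harmonics. We
use instead a multiplier identity for the ultrahyperbolic operator
$\Delta_x-\Delta_y$, in which no lower order coefficient is differentiated. It
gains a derivative along the diagonal, and this gain absorbs unbounded
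potentials. The identity is akin to those of Mukhometov \cite{Mu} and Pestov in
integral geometry, where negative curvature has also been used to absorb lower
order terms \cite{PS}.

The sections are as follows.
\tableofcontents

\section{Carleman estimate and propagation of smallness}\label{sec:carleman}

We work in the setting of Theorem \ref{thm:general}, with $A$ extended by zero to
$M$, and write $\cL=\cL_{A,q}$. Solutions are understood to be in
$H^1_{\rm loc}$. The transpose $\cL^t$, which acts on rows, is an operator of the
same class. We denote geodesic balls by $B(x,\sigma)$ and the norm of $L^2(X)$ by
$\|\cdot\|_X$.

We first remove the terms of order zero, using a frame of solutions as in
\cite{O2}.

\begin{lem}\label{lem:frame}
If $m\in W^{1,2n}_{\rm loc}$ is a matrix with $\cL m=0$, then
\begin{equation}\label{leibniz}
 \cL(mv)=-m\Delta v-2(\nabla m+iAm)\cdot\nabla v,\qquad v\in H^1_{\rm loc}.
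\end{equation}
Near every point there is such a matrix which is invertible.
\end{lem}

\begin{proof}
For smooth $v$, \eqref{leibniz} is the Leibniz rule. It extends by density, since
elements of $W^{1,2n}$ are multipliers of $H^1$. Dilate a coordinate ball of
radius $\sigma$ to the unit ball. Then $\cL+\Delta$ maps $W^{1,2n}$ to
$W^{-1,2n}$ with norm $\cO(\sigma^{1/2})$, while
$\Delta:W^{1,2n}_0\to W^{-1,2n}$ has a uniformly bounded inverse. A Neumann
series gives a solution with $m-I=\cO(\sigma^{1/2})$ in
$W^{1,2n}\subset L^\infty$.
\end{proof}

Locally, then, $u=mv$ solves $\cL u=0$ if and only if
\begin{equation}\label{drift}
 \Delta v=V\cdot\nabla v,\qquad V=-2m^{-1}(\nabla m+iAm)\in L^{2n}.
\end{equation}
The $L^p$ theory of the Laplacian has the following standard consequences. First,
each application of it lowers the reciprocal of the integrability exponent of
$\nabla v$ by $1/(2n)$. Hence $v\in W^{2,2n}_{\rm loc}\subset\mathcal C^1$, and
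\begin{equation}\label{interior}
 |v(x)|+\sigma|\nabla v(x)|\leq C\sigma^{-n}\int_{B(x,\sigma)}|v|
\end{equation}
uniformly for small $\sigma$. In particular, $L^1_{\rm loc}$ limits of solutions
are solutions, and the convergence is locally uniform. Second, if
$\cL u\in L^{2n/3}_{\rm loc}$, then
$u\in W^{1,2n}_{\rm loc}\subset\mathcal C^{1/2}$, with the corresponding
estimate. Third, on a small ball \eqref{drift} has $nN$ solutions whose gradients
form a basis of $\C^{nN}$ at every point. They are obtained from linear boundary
values by a Neumann series in $W^{2,2n}$.

\begin{deft}
A smooth real function $\phi$ is a \emph{strict weight} at $x_0$ if
$\nabla\phi(x_0)\neq0$ and $\nabla^2\phi(x_0)$ has positive trace on every
$2$-plane containing $\nabla\phi(x_0)$.
\end{deft}

This property is conformally invariant. Indeed, replacing $g$ by $e^{2h}g$ adds
$\langle dh,d\phi\rangle g-dh\otimes d\phi-d\phi\otimes dh$ to the Hessian, and
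this form has zero trace on the planes in question.

\begin{prop}\label{prop:carleman}
Let $\phi$ be a strict weight at $x_0$ and let $V\in L^{2n}$. There is a
neighborhood $\omega$ of $x_0$ such that
\[
 t^{3/2}\|e^{t\phi}v\|\leq C\|e^{t\phi}(\Delta-V\cdot\nabla)v\|
\]
for all large $t$ and all $v\in H^2$ with compact support in $\omega$.
\end{prop}

\begin{proof}
A strict weight satisfies H\"ormander's bracket condition for $\Delta$. By
\cite[Section 8.3]{Ho}, for $v$ supported near $x_0$ and large $t$,
\[
 \sum_{j=0}^2t^{3/2-j}\|e^{t\phi}\nabla^jv\|\leq C\|e^{t\phi}\Delta v\|.
\]
Put $f=e^{t\phi}\nabla v$. H\"older's inequality and the Sobolev inequality for
$|f|^2\in W^{1,1}$ give
\[
 \|V\cdot f\|^2\leq C\|V\|^2_{L^{2n}(\omega)}\|f\|\,\|\nabla f\|
 \leq C'\|V\|^2_{L^{2n}(\omega)}\|e^{t\phi}\Delta v\|^2.
\]
This is absorbed when $\omega$ is small.
\end{proof}

Let $X_0$ and $X$ be open subsets of an open set $X_1$, and let $0<a<1$. We say
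that $X$ \emph{has exponent $a$ relative to $(X_0,X_1)$} if
\[
 \|u\|_X\leq C\|u\|_{X_0}^a\|u\|_{X_1}^{1-a}
\]
for all solutions $u\in L^2(X_1)$.

\begin{lem}\label{lem:exponent}
Let $\phi$ be a strict weight at $x_0$, let $\omega$ be a small neighborhood of
$x_0$, and let $\phi_-<\phi_0<\phi_+$ be numbers. Suppose that
$\chi\in\mathcal C_0^\infty(\omega\cap X_1)$ and that $\supp d\chi$ is contained
in the union of $\{\phi\leq\phi_-\}$ and a compact subset of
$X_0\cap\{\phi\leq\phi_+\}$. Then every open set
$X\subset\{\chi=1,\ \phi\geq\phi_0\}$ has exponent
$(\phi_0-\phi_-)/(\phi_+-\phi_-)$ relative to $(X_0,X_1)$.
\end{lem}

\begin{proof}
Apply Proposition \ref{prop:carleman} to $\chi m^{-1}u$ and bound the commutator
by \eqref{interior}. For large $t$ we get
\[
 \|u\|_X\leq Ce^{t(\phi_+-\phi_0)}\|u\|_{X_0}+Ce^{-t(\phi_0-\phi_-)}\|u\|_{X_1}.
\]
With a larger constant this holds for all $t\geq0$. Choose $t$ so that the two
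terms are equal.
\end{proof}

\begin{lem}\label{lem:small}
\textup{(a)} Let $x_0\in X_1$ lie on the boundary of a small geodesic ball $B_0$,
and let $0<a<1$. Some neighborhood of $x_0$ has exponent $a$ relative to
$(X_0,X_1)$, for some $X_0\Subset B_0\cap X_1$.

\textup{(b)} If $X_1$ is connected and $X_0\neq\varnothing$, every
$X\Subset X_1$ has a positive exponent relative to $(X_0,X_1)$. In particular,
solutions have the unique continuation property.
\end{lem}

\begin{proof}
(a) Let $c$ be the midpoint of the radius of $B_0$ ending at $x_0$. For large
$\mu$, the function $\phi=e^{-\mu\dist(\cdot,c)}-e^{-\mu\dist(x_0,c)}$ is a
strict weight at $x_0$, and $\{\phi\geq0\}\subset B_0\cup\{x_0\}$. Take
$\chi_0\in\mathcal C_0^\infty(\omega\cap X_1)$ equal to $1$ near $x_0$. For some
$\eta>0$, the set $\supp d\chi_0\cap\{\phi\geq-\eta\}$ is a compact subset of
$B_0$. Multiply $\chi_0$ by a function of $\phi$ equal to $1$ for
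$\phi\leq\delta$ and to $0$ for $\phi\geq2\delta$. Lemma \ref{lem:exponent} gives
a neighborhood of $x_0$ the exponent $(\eta-\delta)/(\eta+2\delta)$, which tends
to $1$ as $\delta\to0$.

(b) The points having a neighborhood with a positive exponent form a nonempty
open subset of $X_1$. If it were not $X_1$, it would contain a small ball whose
boundary meets its complement in $X_1$. Part (a), composed with the inequality
already known on compact subsets of this ball, gives a contradiction.
\end{proof}

\section{Construction of solutions in two variables}\label{sec:two}

Write $\cL_j=\cL_{A_j,q_j}$. A \emph{bisolution} on an open subset of $M\times M$
is a continuous matrix function $K(x,y)$ whose columns solve $\cL_1u=0$ in $x$
and whose rows solve $\cL_2^tv=0$ in $y$. Applying the preceding section in each
variable, we see that bisolutions have the unique continuation property and are
preserved by $L^2_{\rm loc}$ limits. The square integrable bisolutions on a
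product form the Hilbert tensor product of the two spaces of solutions.

The three lemmas below are versions for rough coefficients of results in
\cite[Section 3]{O1} and \cite[Section 3]{CJLT}. The first uses the classical
method of doubly orthogonal expansions; compare \cite{Ze}.

\begin{lem}\label{lem:cross}
Let $K$ be a square integrable bisolution on
$(X_1\times Y_0)\cup(X_0\times Y_1)$. Suppose that $X$ has exponent $a$ relative
to $(X_0,X_1)$ for $\cL_1$, that $Y$ has exponent $b$ relative to $(Y_0,Y_1)$ for
$\cL_2^t$, and that $a+b>1$. Then there is a bisolution on $X\times Y$ which
equals $K$ wherever $x\in X_0$ or $y\in Y_0$.
\end{lem}

\begin{proof}
Let $\mathcal H$ be the Hilbert space of solutions of $\cL_1$ in $L^2(X_1)$, and
let $\iota:\mathcal H\to L^2(X_0)$ be the restriction. For $j\geq0$, let $P_j$ be
the spectral projection of $\iota^*\iota$ on $(4^{-j-1},4^{-j}]$. The formula
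\[
 K_j(\cdot,y)=(\iota^*\iota)^{-1}P_j\,\iota^*\big(K(\cdot,y)|_{X_0}\big)
\]
defines a bisolution on $X_1\times Y_1$ of norm at most $C2^j$. For $y\in Y_0$ we
have $K_j=P_jK$, so $\|K_j\|_{X_1\times Y_0}\leq C$. The hypothesis on $Y$ and
H\"older's inequality give $\|K_j\|_{X_1\times Y}\leq C2^{j(1-b)}$. The
hypothesis on $X$ gives $\|u\|_X\leq C2^{-ja}\|u\|_{X_1}$ for
$u\in P_j\mathcal H$. Therefore $\sum K_j$ converges in $L^2(X\times Y)$.

For $y\in Y_0$, the difference $K-\sum K_j$ takes its values in $\ker\iota$,
whose elements vanish on $X$. On $X_0\times Y_1$ we have $\sum\iota K_j=PK$, where
$P$ is the orthogonal projection on the closure of $\iota\mathcal H$. The
function $K-PK$ solves $\cL_2^t$ in $y$ and vanishes for $y\in Y_0$, hence for
$y\in Y$.
\end{proof}

\begin{deft}
A real function $\Theta(x,y)$ is \emph{admissible} at $(x_0,y_0)$ if, near this
point, it is smooth and
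\[
 \Theta(x,y)-\Theta(x_0,y_0)\geq\phi_1(x)+\phi_2(y),
\]
where $\phi_1,\phi_2$ are strict weights at $x_0,y_0$ and
$\phi_1(x_0)=\phi_2(y_0)=0$.
\end{deft}

Note that $d\Theta\neq0$ at such a point.

\begin{lem}\label{lem:local}
Let $\Theta$ be admissible and zero at $(x_0,y_0)$. A bisolution defined on
$\{\Theta>0\}$ near this point extends to a neighborhood of it.
\end{lem}

\begin{proof}
Use coordinates centered at $x_0$ and $y_0$. After subtracting small quadratic
forms from the weights, we have
$\Theta\geq\phi_1+\phi_2+c(|x|^2+|y|^2)$ for $|x|,|y|\leq\ell$, with $c,\ell>0$
small. For small $\eta>0$ put $\delta=c'\eta^2$ and
\begin{align*}
 X_1&=\{|x|<\ell,\ \phi_1>-\eta-8\delta\},\\
 X_0&=\{x\in X_1:\phi_1>\eta\text{ or }|x|>\ell/2\},\\
 X&=\{|x|<\ell/2,\ -\delta<\phi_1<\eta+\delta\}.
\end{align*}
Define $Y_1,Y_0,Y$ in the same way with $\phi_2$. Since $\phi_1\geq\eta$ implies
$|x|\geq\eta/C$, on the closure of $X_0\times Y_1$ we have
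\[
 \Theta\geq\min\big(c\eta^2/C^2-8\delta,\ c\ell^2/4-2\eta-16\delta\big)>0
\]
if $c'$ and $\eta$ are small. The same holds on the closure of $X_1\times Y_0$.
So the bisolution is defined and bounded on both sets.

Let $\chi$ be the product of two cutoffs. The first is a function of $\phi_1$,
equal to $1$ on $[-\eta-6\delta,\eta+\delta]$ and supported in
$[-\eta-7\delta,\eta+2\delta]$. The second equals $1$ for $|x|\leq2\ell/3$ and is
supported in $|x|<\ell$. By Lemma \ref{lem:exponent}, $X$ has exponent
$(\eta+5\delta)/(2\eta+8\delta)>1/2$, and so has $Y$. Lemma \ref{lem:cross} gives
a bisolution on $X\times Y$.

A segment from $x_0$ in the direction of $\nabla\phi_1$ reaches $X_0$ inside $X$.
Its product with $\{y_0\}$ lies in $\{\Theta>0\}$, except for its initial point.
By unique continuation along this segment, the new bisolution agrees with the
given one on the side $\Theta>0$ near $(x_0,y_0)$.
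\end{proof}

\begin{lem}\label{lem:slide}
Let $\Theta_t$, $t_0\leq t\leq t_1$, be real functions on an open set
$O\subset M\times M$, jointly continuous and nondecreasing in $t$, and put
$O_t=\{\Theta_t>0\}$. Let $K$ be a bisolution on an open set $O'\subset O$.
Assume that
\begin{enumerate}
\item[(i)] $O_{t_0}\subset O'$, and every component of every $O'\cap O_t$ meets
$O_{t_0}$;
\item[(ii)] $E=\{\Theta_{t_1}\geq0\}\setminus O'$ is compact;
\item[(iii)] $\Theta_t$ is admissible at each point of $E\cap\{\Theta_t=0\}$.
\end{enumerate}
Then $K$ extends to a bisolution on $O'\cup O_{t_1}$.
\end{lem}

\begin{proof}
By (i), any extension of $K|_{O_{t_0}}$ to $O_t$ agrees with $K$ on $O'\cap O_t$.
Since $O_t=\bigcup_{t'<t}O_{t'}$ for $t>t_0$, Zorn's lemma gives a maximal
extension $K_t$ of this kind. Suppose that $t<t_1$.

Attach a germ of bisolution to each point of the closed set
$\{\Theta_t\geq0\}$: that of $K_t$ in $O_t$, that of $K$ in $O'$, and that of
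Lemma \ref{lem:local} at the remaining points. Near one of the latter,
$\{\Theta_t=0\}$ is a hypersurface, and a germ at a point of this hypersurface is
determined by its values in $O_t$. Hence these germs form a section of the sheaf
of bisolutions. A section over a closed subset of a metrizable space extends to a
neighborhood \cite[II.3.3]{Go}. Call the extension $\tilde K$.

Choose an open set $D$ with $E\subset D\Subset O$. By compactness, if $t'>t$ is
close to $t$, then $\tilde K$ is defined near $\bar D\cap\{\Theta_{t'}\geq0\}$
and equals $K$ near $\p D\cap\{\Theta_{t'}\geq0\}$. Using $\tilde K$ in $D$ and
$K$ outside, we extend $K_t$ to $O_{t'}$. This contradicts maximality.
\end{proof}

\section{Towards recovering the gauge}\label{sec:green}

Assume from now on that
$\mathcal C^\Gamma_{A_1,q_1}=\mathcal C^\Gamma_{A_2,q_2}$. Let $B$ be a finite
union of small balls centered on $\Gamma$, with
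$\bar B\cap\p\Omega\subset\Gamma$. Choose a small ball
$U\Subset B\setminus\bar\Omega$ and put
\[
 \tilde\Omega=\Omega\cup B,\qquad Z=\tilde\Omega\setminus\bar U.
\]
Both sets are connected.

\begin{lem}\label{lem:green}
There is a finite rank operator $S$, with kernel in
$\mathcal C_0^\infty(U\times U)$, such that both
$\cL_j+S:H^1_0(\tilde\Omega)\to H^{-1}(\tilde\Omega)$ are invertible. On
$Z\times Z$ minus the diagonal, the kernels $G_j(x,y)$ of the inverses are
continuous and solve $\cL_j$ in $x$ and $\cL_j^t$ in $y$. On compact subsets of
$Z\times Z$,
\begin{equation}\label{greenbound}
 |G_j(x,y)|\leq C\dist(x,y)^{3/2-n}.
\end{equation}
If $f\in\mathcal C_0^\infty(\tilde\Omega\setminus\bar\Omega)$, then $G_1f=G_2f$
on $\tilde\Omega\setminus\bar\Omega$.
\end{lem}

\begin{proof}
The lower order terms are compact, so $\cL_j$ is Fredholm of index zero. By
unique continuation, restriction to $U$ is injective on the kernels of $\cL_j$
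and $\cL_j^t$. Choose families $(e_a)$ and $(f_a)$ in $\mathcal C_0^\infty(U)$
dual to bases of these two kernels, and put $S_ju=\sum f_a\int e_au$. If
$(\cL_j+S_j)u=0$, pairing with $\ker\cL_j^t$ gives $\int e_au=0$ for all $a$, and
then $u=0$. So $\cL_j+S_j$ is invertible. By the analytic Fredholm theorem,
$S=(1-t)S_1+tS_2$ suits both operators for $t$ outside a discrete set.

By local regularity, $G_j$ maps $L^{2n/3}\subset H^{-1}$ continuously to
$\mathcal C^{1/2}_{\rm loc}(Z)$. Hence $x\mapsto G_j(x,\cdot)$ is continuous from
$Z$ to $L^{2n/(2n-3)}$. Its averages over small balls solve $\cL_j^t$ in $Z$ away
from these balls, so $G_j(x,\cdot)$ does so away from $x$. Now \eqref{interior}
gives joint continuity and \eqref{greenbound}. Averaging in $y$ gives the
equation in $x$.

Finally, $u_1=G_1f$ solves $\cL_1u_1=0$ in $\Omega$, and its trace on $\p\Omega$
is supported in $\Gamma$. Replace it in $\Omega$ by a solution of $\cL_2$ with
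the same Cauchy data. The result $u_2$ differs from $u_1$ by an element of
$H^1_0(\Omega)$ and satisfies $(\cL_2+S)u_2=f$ weakly in $\tilde\Omega$. Thus
$u_2=G_2f$.
\end{proof}

We call an open set $\omega\subset Z$ \emph{matched} if, for almost every
$x\in\omega$,
\begin{equation}\label{matched}
 f\in\mathcal C_0^\infty(U),\quad G_2f(x)=0\quad\Longrightarrow\quad G_1f(x)=0.
\end{equation}

\begin{lem}\label{lem:gauge}
On a matched set there is a unique matrix $F\in W^{1,2n}_{\rm loc}$ such that
$G_1f=FG_2f$ for all $f\in\mathcal C_0^\infty(U)$. It satisfies \eqref{gauge}
there.
\end{lem}

\begin{proof}
We begin with Runge approximation. Let $D\Subset Z$ be a small ball and let $u$
solve $\cL_2u=0$ near $\bar D$. Suppose that a row $e\in L^2(D)$ annihilates all
$G_2f$, $f\in\mathcal C_0^\infty(U)$. Then $z=G_2^te$ vanishes on $U$, so
$\cL_2^tz=e$. By unique continuation $\supp z\subset\bar D$, whence
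$\int eu=\langle z,\cL_2u\rangle=0$. Thus $u$ is a limit of functions $G_2f$ in
$L^2(D)$, and so locally uniformly in $D$.

Let $m$ be the invertible matrix of Lemma \ref{lem:frame} for $\cL_2$.
Approximating its columns, we find $f_1,\dots,f_N$ such that the matrix
$(G_2f_a)$ is invertible near a given point. By \eqref{matched}, linearity and
continuity, $F=(G_1f_a)(G_2f_a)^{-1}$ has the required property there, and it is
the only possible choice. By approximation again, multiplication by $F$ takes
local solutions of $\cL_2$ to solutions of $\cL_1$.

Let $\cL_2(mv)=0$. Applying \eqref{leibniz} to $\cL_2,m$ and to $\cL_1,Fm$, we
get
\[
 (\nabla F+iA_1F-iFA_2)\,m\cdot\nabla v=0.
\]
The gradients of such $v$ span, so the first equation in \eqref{gauge} holds. It
implies
\begin{equation}\label{intertwine}
 \cL_1(Fu)=F\cL_2u+(q_1F-Fq_2)u,
\end{equation}
and $u=m$ gives the second.
\end{proof}

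We shall use the following fact. Suppose that $H\in W^{1,2n}_{\rm loc}$ and
$|dH|\leq a|H|$ on a bounded connected Lipschitz domain, with $a\in L^{2n}$. Then
\begin{equation}\label{morrey}
 \text{either }H=0,\text{ or }\log|H|\text{ is bounded.}
\end{equation}
Indeed, Morrey's inequality bounds the oscillation of $\log(|H|+\eps)$
independently of $\eps>0$.

A union of matched sets is matched, and $Z\setminus\bar\Omega$ is matched with
$F=I$. Let $W$ be a component of the largest matched set which meets
$Z\setminus\bar\Omega$. We want to show that $W=Z$. For $x\neq y$ in $Z$ define
\begin{equation}\label{mixed}
 K(x,y)=\begin{cases}F(x)G_2(x,y),&x\in W,\\ G_1(x,y)F(y),&y\in W.\end{cases}
\end{equation}
By \eqref{intertwine} and its transpose, both expressions are bisolutions. They
agree when $x,y\in W\setminus\bar\Omega$, by Lemma \ref{lem:green}. Since
$W\times W$ minus the diagonal is connected, $K$ is well defined.

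Suppose that $W\neq Z$. Then there are a small ball $B_0\Subset Z$ contained in
$W$ and a point $x_0\in\p B_0\setminus W$. By \eqref{morrey}, $F$ is bounded on
$B_0$. For small $\ell>0$, let $c_\ell$ be the point at distance $\ell$ from
$x_0$ on the radius of $B_0$ ending at $x_0$. We use normal coordinates centered
at $c_\ell$. Thus $\{|x|<\ell\}\subset B_0$ and $|x_0|=\ell$.

\begin{prop}\label{prop:initial}
Let $0<\eps<1$. If $\ell$ is small enough, there is a bisolution on
\[
 \{|x|,|y|<4\ell,\ x\neq y\}\cap\{|x|<\ell\text{ or }|x-y|>\eps\ell\}
\]
which equals $F(x)G_2(x,y)$ for $|x|<\ell$.
\end{prop}

\begin{proof}
Put $x^*=x/|x|^2$. In the coordinates $x^*$, the metric $|x|^{-4}g$ has
coefficients $\delta_{ij}+\cO(|x^*|^{-2})$ and Christoffel symbols
$\cO(|x^*|^{-3})$, uniformly in $\ell$. The Euclidean Hessian of $|x^*|^{1/2}$
has trace at least $\frac14|x^*|^{-3/2}$ on every plane. By conformal invariance,
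we can therefore fix a small $\ell_2>0$, independent of $\ell$, such that
$e\cdot x^*+|x^*|^{1/2}$ is a strict weight on $0<|x|<\ell_2$ for every unit
vector $e$. Since $|x^*-y^*|=\max_ee\cdot(x^*-y^*)$, the function
\[
 \Theta=|x^*-y^*|+|x^*|^{1/2}+|y^*|^{1/2}
\]
is admissible everywhere on $O=\{0<|x|,|y|<\ell_2,\ x\neq y\}$.

Let $X_1=B(x_0,\ell_2/4)$ and
\[
 Y_1=\{\ell_2/3<\dist(\cdot,x_0)<3\ell_2\},\quad
 Y=\{\ell_2/2<\dist(\cdot,x_0)<2\ell_2\}.
\]
With $X_0=X_1\cap B_0$ and $Y_0=Y_1\cap B_0$, the kernel \eqref{mixed} is bounded
on $(X_1\times Y_0)\cup(X_0\times Y_1)$. By Lemma \ref{lem:small}, $Y$ has an
exponent $b>0$, and some ball $X=B(x_0,2\ell_1)$ has an exponent $a>1-b$. So $K$
extends to $X\times Y$ by Lemma \ref{lem:cross}. In the same way it extends to
$Y\times X$, after decreasing $\ell_1$. The number $\ell_1$ does not depend on
$\ell$.

Write $r_-=\min(|x|,|y|)$ and $r_+=\max(|x|,|y|)$. For $\ell\ll\ell_1$, these two
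extensions and \eqref{mixed} together define a bisolution on
\[
 O'=O\cap\big(\{r_-<\ell\}\cup\{r_-<\ell_1,\ r_+>2\ell_2/3\}\big).
\]
We apply Lemma \ref{lem:slide} to $\Theta_t=\Theta+t$, with
$-3/\ell\leq t\leq-\eps/(16\ell)$. Outside $O'$ we have
$\Theta\leq2/\ell+2\ell^{-1/2}<3/\ell$. Starting from $(x,y)\in O'$, move the
point nearer the origin radially towards it. The pair stays in $O'$ and $\Theta$
increases to $+\infty$. This proves (i). On $E$ we have $r_-\geq\ell$ and, for
small $\ell$,
\[
 2/r_-\geq|x^*-y^*|\geq\eps/(16\ell)-2\ell^{-1/2}>2/\ell_1.
\]
Hence $r_-<\ell_1$, and therefore $r_+\leq2\ell_2/3$. This proves (ii), and (iii)
was checked above.

Thus $K$ extends to $\{\Theta>\eps/(16\ell)\}$. Since
$|x^*-y^*|=|x-y|/(|x||y|)$, this set contains the pairs in $O$ with
$|x|,|y|<4\ell$ and $|x-y|>\eps\ell$. Near $x=0$ or $y=0$ we keep the
definition \eqref{mixed}.
\end{proof}

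\section{Moving to the diagonal}\label{sec:diag}

Near $x_0$, fix invertible matrices $m$ and $m'$ whose columns solve $\cL_1$ and
whose rows solve $\cL_2^t$, respectively, and write $K=m(x)k(x,y)m'(y)$. Dilate
the coordinates and the metric so that $\ell$ becomes $1$. Then
\begin{equation}\label{system}
 \Delta_xk=V_1(x)\cdot\nabla_xk,\qquad\Delta_yk=\nabla_yk\cdot V_2(y).
\end{equation}
By \eqref{interior}, $\nabla k$ is locally bounded, so adding the two equations
shows that $k\in H^2_{\rm loc}$. Put $r=|x-y|$ and
\[
 O=\{\tfrac12<|x|<3,\ 0<r<\tfrac18\},\qquad
 O'=O\cap\{|x|<1\text{ or }r>\eps\}.
\]
Given any $\eps,\beta>0$, we can take $\ell$ so small that, on $\{|x|<4\}$,
\begin{equation}\label{flat}
 \|g_{ij}-\delta_{ij}\|_{\mathcal C^2}+\|V_1\|_{L^{2n}}+\|V_2\|_{L^{2n}}\leq\beta,
\end{equation}
and that $k$ is defined on $O'$ with
\begin{equation}\label{known}
 |k|\leq C_0r^{3/2-n}\quad\text{on }O'
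\end{equation}
for some $C_0$. Here we use \eqref{greenbound}, and Proposition
\ref{prop:initial} with $\eps/2$.

\begin{prop}\label{prop:diag}
Let $\delta=1/(100n)$. If $\eps$ and $\beta$ are small enough, depending only on
$n$ and $N$, then $K$ extends from $O'$ to $O\cap\{|x|<2\}$, and
\[
 \int_{O\cap\{|x|<1+\delta\}}r^{n-2}|K|^2\,dx\,dy<\infty.
\]
\end{prop}

This bound allows the singularity of a Green function and excludes that of its
derivatives. Its proof occupies the rest of the section. We shall fix small
constants $\rho$, $R_0$, $\eps$, $\beta$ in this order. The constants implicit in
$\lesssim$, $\approx$ and $\cO$ depend only on $n$, $N$ and the constants already
fixed. They never depend on the parameter $\tau$.

\medskip\noindent\emph{A family of negatively curved metrics.}
On the annulus $\frac14<|x|<4$ let $\psi=|x|^{-1}-\frac12$. For
$\tau\geq\tau_0=1000$, define $h=h_\tau(x)>0$ and $\lambda$ by
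\[
 \frac h\tau-\frac1h=\psi,\qquad
 \lambda=\frac{\p h}{\p\psi}=\frac1{h^{-2}+\tau^{-1}}.
\]
Since $\psi>-\frac14$, we have $h\geq3.9$. Also
$0\leq\p\lambda/\p\psi=2\lambda^3/h^3\leq\lambda^2$. It follows that
\begin{equation}\label{hder}
 12\leq\lambda\leq h^2,\qquad|\p h|\lesssim\lambda,\qquad
 |\p^2h|+|\p\lambda|\lesssim\lambda^2.
\end{equation}
The function $h_\tau$ is strictly increasing in $\tau$, and
\begin{equation}\label{hsize}
 \tau\psi\leq h_\tau\leq\tau\psi_++\sqrt\tau\leq4\tau,\qquad
 h_\tau\leq1/|\psi|\ \text{ where }\psi<0.
\end{equation}
For $\tau\geq\tau_0^2$ we also have
\begin{equation}\label{hroot}
 h_\tau\leq64\,h_{\sqrt\tau}^4.
\end{equation}
This is clear if $h_{\sqrt\tau}\geq\tau^{1/4}/2$. Otherwise
$-\psi\geq3/(4h_{\sqrt\tau})$, and we use the last bound in \eqref{hsize}.

The sectional curvature of $\tilde g=e^{2h}g$ on a plane $\Pi$ is given by
\[
 e^{2h}\sec_{\tilde g}(\Pi)=\sec_g(\Pi)-\tr_\Pi\nabla^2h-|(\nabla h)_{\Pi^\perp}|^2.
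\]
Since $\p\lambda/\p\psi\geq0$ and $\lambda\geq12$, the right-hand side is at most
\[
 \sec_g(\Pi)-\lambda\big(\tr_\Pi\nabla^2\psi+12|(\nabla\psi)_{\Pi^\perp}|^2\big).
\]
For the Euclidean metric the bracket equals
$(1-3a)|x|^{-3}+12a|x|^{-4}\geq1/64$, where $a=|(x/|x|)_{\Pi^\perp}|^2$. Hence,
for small $\beta$,
\begin{equation}\label{curv}
 -C\lambda\kappa\leq\sec_{\tilde g}\leq-\kappa/100,\qquad
 \kappa=\lambda e^{-2h}.
\end{equation}

Let $R=R_\tau(x,y)$ be the distance of $\tilde g$ in the annulus, and let
\[
 \cN_\tau=\{(x,y)\in O:r<\rho\,h_\tau(x)^{-3}\}.
\]
On this set $r\lambda^{3/2}\leq\rho$. By \eqref{hder}, the functions $h$, $e^h$
and $\lambda$ are comparable to their values at $x$ on a ball of radius
$c/\lambda(x)$ about $x$. When this ball is dilated to unit size, the
coefficients of $e^{-2h(x)}\tilde g$ are uniformly elliptic and bounded in
$\mathcal C^2$. For small $\rho$, the usual local theory of geodesics thus gives
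the following facts on $\cN_\tau$. The minimizing geodesic from $x$ to $y$ is
unique, and parallel transport along it has matrix $I+\cO(\lambda r)$. The
function $R$ is smooth, it increases as $y$ moves away from $x$ on a Euclidean
ray, and $R\approx e^hr$. Moreover, on all of $O$,
\begin{equation}\label{Rlower}
 R\gtrsim e^{h(x)}\min\big(r,\rho\,h(x)^{-3}\big).
\end{equation}

We need two further facts on $\cN_\tau$, in which norms and derivatives are those
of $\tilde g$. By \eqref{curv} and Hessian comparison,
\begin{equation}\label{laplace}
 R\,\tilde\Delta_xR=n-1+\cO(\lambda^2r^2),\qquad
 R\,\tilde\Delta_yR=n-1+\cO(\lambda^2r^2).
\end{equation}
Identify the tangent spaces at $x$ and $y$ by parallel transport, and let $\perp$
denote the component normal to the geodesic. For $\zeta=(\xi,-\eta)$, the Hessian
of $R$ on the product satisfies
\begin{equation}\label{hessian}
 \tilde\nabla^2R(\zeta,\zeta)\gtrsim R^{-1}|\xi^\perp+\eta^\perp|^2
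 +\kappa R\big(|\xi^\perp|^2+|\eta^\perp|^2\big).
\end{equation}
Indeed, let $J$ be the Jacobi field with end values $\xi^\perp$ and
$-\eta^\perp$. The second variation formula and \eqref{curv} bound the left-hand
side below by $\int_0^R(|J'|^2+c\kappa|J|^2)$. We conclude using
$\kappa R^2\lesssim1$ and
\[
 |J(R)-J(0)|^2\leq R\int_0^R|J'|^2,\qquad
 \sup|J|^2\leq\frac2R\int_0^R|J|^2+2R\int_0^R|J'|^2.
\]

\medskip\noindent\emph{The energy estimate.}
For $R_0>0$ put
\[
 w=R^{n-1/2},\qquad s=(1-R_0/R)_+,\qquad T=(\p_{x_j}+\p_{y_j})_{1\leq j\leq n}.
\]
In the next lemma, all integrals are taken over $\{R>R_0\}$.

\begin{lem}\label{lem:energy}
If $\rho$ is small enough, the following holds uniformly in $\tau$ and $R_0$. For
$v\in H^2$ with compact support in $\cN_\tau$, set
\[
 \cE(v)=\int\frac w{r^2}\Big(\lambda|v|^2+\frac{s^2}\lambda|Tv|^2\Big)dx\,dy.
\]
Then
\begin{equation}\label{energy}
 \cE(v)\lesssim\int ws^3\big(|\Delta_xv|^2+|\Delta_yv|^2\big)\,dx\,dy,
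\end{equation}
and, for $0\leq b\in L^n(\R^n)$,
\begin{equation}\label{sobolev}
 \int\big(b(x)+b(y)\big)\frac{ws}{r^2}|v|^2\,dx\,dy\lesssim\|b\|_{L^n}\cE(v).
\end{equation}
\end{lem}

\begin{proof}
We may assume that $v$ is real and scalar. We first work with the norms and the
volume of $\tilde g$, and with a real $u\in H^2$ compactly supported in
$\cN_\tau$. Write $\xi=\tilde\nabla_xu$ and $\eta=\tilde\nabla_yu$. Primes denote
derivatives in $R$, so $s'=(1-s)/R$. The multipliers below vanish at $R=R_0$, so
there are no boundary terms.

Let $\Box=\tilde\Delta_x-\tilde\Delta_y$, $\zeta=(\xi,-\eta)$ and
\[
 u_\parallel=\langle\tilde\nabla_xR,\xi\rangle-\langle\tilde\nabla_yR,\eta\rangle.
\]
Up to sign, $u_\parallel$ is the component of $\xi+\eta$ along the geodesic. Put
$\theta=ws^2/R$, so that $\theta'\geq ws/(2R^2)$. Since
$|\tilde\nabla_xR|=|\tilde\nabla_yR|=1$, the vector field
$\theta\,(\tilde\nabla_xR,-\tilde\nabla_yR)$ has divergence $\theta\,\Box R$.
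Multiplying $\Box u$ by $\theta u_\parallel$ and integrating by parts, we obtain
\[
 \int\theta'u_\parallel^2+\theta\,\tilde\nabla^2R(\zeta,\zeta)
 =-\int\theta\,u_\parallel\,\Box u
 +\frac12\int\theta\,\Box R\,\big(|\xi|^2-|\eta|^2\big).
\]
By \eqref{laplace},
$|\Box R|\lesssim r\lambda^2e^{-h}\lesssim\rho\sqrt\kappa$. Also
$|\xi|^2-|\eta|^2=\langle\xi+\eta,\xi-\eta\rangle$. Hence \eqref{hessian} and the
Cauchy--Schwarz inequality give
\begin{multline}\label{first}
 \int ws^2\Big(\frac{|\xi+\eta|^2}{R^2}+\kappa|\xi^\perp|^2+\kappa|\eta^\perp|^2\Big)\\
 \lesssim\int ws^3(\Box u)^2+\rho^2\int\kappa ws^2\big(|\xi|^2+|\eta|^2\big).
\end{multline}

To recover the radial derivatives, fix $x$ and integrate in $y$ only. Let
$u_R=\langle\tilde\nabla_yR,\eta\rangle$ and $a=Rws^3$. Rellich's identity for
the multiplier $au_R$ reads
\begin{multline*}
 \frac12\int(a'-a\tilde\Delta_yR)u_R^2
 =\frac12\int(a'+a\tilde\Delta_yR)|\eta^\perp|^2\\
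 -\int a\,\tilde\nabla_y^2R(\eta,\eta)-\int au_R\tilde\Delta_yu.
\end{multline*}
Here $a'=w\big((n+\frac12)s^3+3s^2(1-s)\big)$. By \eqref{laplace}, both
$a'\pm a\tilde\Delta_yR$ are comparable to $ws^2$. Since
$\tilde\nabla_y^2R\geq0$,
\begin{equation}\label{second}
 \int ws^2|\eta|^2\lesssim\int ws^2|\eta^\perp|^2+R^2ws^4(\tilde\Delta_yu)^2.
\end{equation}
By \eqref{laplace} again, the field $R^{-1}ws\tilde\nabla_yR$ has divergence at
least $w/R^2$. Integrating this against $u^2$ yields Hardy's inequality
\begin{equation}\label{third}
 \int wR^{-2}u^2\leq4\int ws^2|\eta|^2.
\end{equation}
Multiply \eqref{second} and \eqref{third} by $\kappa(x)$ and integrate in $x$. Do
the same with $x$ and $y$ exchanged, and recall that $\kappa(x)\approx\kappa(y)$
and $\kappa R^2\lesssim1$. For small $\rho$ the last term of \eqref{first} is
then absorbed, and we get
\begin{multline}\label{riem}
 \int ws^2\Big(\frac{|\xi+\eta|^2}{R^2}+\kappa|\xi|^2+\kappa|\eta|^2\Big)
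 +\frac{\kappa w}{R^2}u^2\\
 \lesssim\int ws^3\big((\tilde\Delta_xu)^2+(\tilde\Delta_yu)^2\big).
\end{multline}

We return to the metric $g$ by taking $u=\Lambda v$, where
$\Lambda=e^{-(n-2)(h(x)+h(y))/2}$. The volume element in \eqref{riem} is
comparable to $\Lambda^{-2}e^{4h}dx\,dy$. With this choice of $\Lambda$ the first
order terms cancel:
\[
 \tilde\Delta_xu=e^{-2h(x)}\Lambda\big(\Delta_xv+\cO(\lambda^2)v\big),
\]
and likewise in $y$. The estimate on parallel transport gives
\begin{equation}\label{Tu}
 |Tu|\lesssim e^h\big(|\xi+\eta|+\lambda r|\eta|\big),
\end{equation}
and $\Lambda|Tv|\lesssim|Tu|+\lambda|u|$. Since $R\approx e^hr$ and
$\kappa=\lambda e^{-2h}$, it follows that $\cE(v)$ is bounded by a constant times
the left-hand side of \eqref{riem}. Thus
\[
 \cE(v)\lesssim\int ws^3\big(|\Delta_xv|^2+|\Delta_yv|^2+\lambda^4v^2\big)\,dx\,dy.
\]
As $\lambda^4\lesssim\rho^2\lambda/r^2$, the last term is absorbed. This proves
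\eqref{energy}.

For the function $R$ itself, $\xi+\eta=0$, so \eqref{Tu} gives
$|TR|\lesssim\lambda R$. Hence $|T(ws)|\lesssim\lambda w$. Since $Tr=0$, the
function $\Phi=wsr^{-2}v^2$ satisfies
\[
 \int|T\Phi|\,dx\,dy\lesssim\int\frac w{r^2}\big(\lambda v^2+s|v||Tv|\big)\,dx\,dy
 \lesssim\cE(v).
\]
For each $z$, apply H\"older's inequality and the embedding
$W^{1,1}\subset L^{n/(n-1)}$ to $x\mapsto\Phi(x,x+z)$. Integration in $z$ gives
\eqref{sobolev}.
\end{proof}

We now fix $\rho$. Since $e^hh^{-12}$ is bounded below, \eqref{Rlower} and
\eqref{hroot} allow us to fix $R_0>0$ such that, on $O$,
\begin{equation}\label{outer}
 r\geq\tfrac18\rho\,h_\tau(x)^{-3}\quad\Longrightarrow\quad
 R_\tau>2R_0\ \text{ and }\ R_{\sqrt\tau}>2R_0,
\end{equation}
the last inequality being asserted for $\tau\geq\tau_0^2$. By \eqref{hsize},
$h_\tau\leq12$ for $|x|\geq2.4$. So we can fix $\eps<1/10$ such that, on $O$,
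\begin{equation}\label{far}
 r\leq\eps\quad\Longrightarrow\quad R_\tau<R_0
 \quad\text{whenever }\tau=\tau_0\text{ or }|x|\geq\tfrac52.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:diag}]
\emph{Step 1: continuation.} Apply Lemma \ref{lem:slide} to
$\Theta_\tau=R_\tau-R_0$ on an interval $[\tau_0,\tau_1]$. By \eqref{far},
$O_{\tau_0}\subset O'$. Starting from a point of $O'\cap O_\tau$, move $y$ away
from $x$ along a ray. By the monotonicity of $R$ and \eqref{outer}, the pair
stays in $O'\cap O_\tau$ and reaches $O_{\tau_0}$. This gives (i). On $E$ we have
$1\leq|x|\leq\frac52$ and $c(\tau_1)\leq r\leq\eps$, which gives (ii).

A point where $R=R_0$ lies in $\cN_\tau$. Take $\tilde g$-normal coordinates
$z_1,z_2$ at its two components, and let $\nu_1,\nu_2$ be the two unit gradients
of $R$ there. By \eqref{hessian} and Taylor's formula, for some $c>0$ and small
$z_j$,
\[
 R-R_0\geq\sum_{j=1}^2\Big(\nu_j\cdot z_j+c|z_j^\perp|^2-\frac c4|z_j|^2\Big).
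\]
The Hessian of the $j$-th term has trace $c$ on planes containing $\nu_j$. So
both terms are strict weights for $\tilde g$, hence for $g$. This gives (iii).

Thus $K$ extends to every $O_\tau$, and the extensions agree by unique
continuation along the rays. If $|x|<2$, then $h_\tau(x)\to\infty$, so
$R_\tau(x,y)\to\infty$ by \eqref{Rlower}. This proves the first assertion.

\smallskip
\emph{Step 2: the weighted bound.} Put
\[
 \mu(\tau)=C_0+\sup\{r^{n-3/2}|k(x,y)|:(x,y)\in O,\ R_\tau\geq2R_0\}.
\]
This is nondecreasing in $\tau$, and finite by \eqref{known} and the compactness
of $E$. Fix $\tau\geq\tau_0^2$ and let
\[
 \Sigma=O_\tau\cap\big\{|x|<1\ \text{ or }\ |x|>\tfrac52\ \text{ or }\
 r\geq\tfrac18\rho\,h(x)^{-3}\big\}.
\]
By \eqref{known}, \eqref{far} and \eqref{outer},
\begin{equation}\label{edge}
 |k|\leq\mu(\sqrt\tau)\,r^{3/2-n}\quad\text{on }\Sigma.
\end{equation}

Let $\chi=\chi_1(|x|)\chi_2(rh(x)^3/\rho)$. Here $\chi_1$ equals $1$ on
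$[1-\delta,2.7]$ and is supported in $(1-2\delta,2.9)$, while $\chi_2$ equals $1$
on $[0,\frac14]$ and vanishes beyond $\frac12$. The derivatives of $\chi$ of
order at most two are $\cO(\tau^6)$. The set $\supp\chi\cap\{R\geq R_0\}$ is
compact in $\cN_\tau\cap O_{\tau+1}$. Hence Lemma \ref{lem:energy} applies to
$v=\chi k$, cut off inside $\{R<R_0\}$, and $\cE(v)$ is finite. By
\eqref{system},
\begin{equation}\label{rhs}
 |\Delta_xv|+|\Delta_yv|\lesssim\chi\big(|V_1(x)|+|V_2(y)|\big)|\nabla k|
 +\tau^6\big(|k|+|\nabla k|\big)1_{\supp d\chi}.
\end{equation}

For $z=(x,y)\in\supp\chi\cap O_\tau$, let $Q_z$ be the product of the balls of
radius $\sigma=c\,rs$ about $x$ and $y$, where $c\ll\delta$ is a small constant.
On $Q_z$, the function $R$ varies by $\cO(e^h\sigma)=\cO(c(R-R_0))$. So
$Q_z\subset\cN_\tau\cap O_\tau$, and $w,r,s$ are comparable on $Q_z$ to their
values at $z$. If $z\in\supp d\chi$, then $Q_z\subset\Sigma$. If $z\notin\Sigma$,
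then $\chi=1$ on $Q_z$. By \eqref{interior} in each variable,
\begin{equation}\label{point}
 |k(z)|^2+\sigma^2|\nabla k(z)|^2\lesssim\sigma^{-2n}\int_{Q_z}|k|^2.
\end{equation}

Let $Q=\bigcup Q_z$, and let $b$ be the Hardy--Littlewood maximal function of
$(|V_1|^2+|V_2|^2)1_{|x|<4}$. By \eqref{flat}, $\|b\|_{L^n}\lesssim\beta^2$.
Insert \eqref{rhs} and \eqref{point} in \eqref{energy} and change the order of
integration. This replaces $|V_j|^2$ by its averages over balls of radius
comparable to $\sigma$, which are at most $b$. We obtain
\[
 \cE(v)\lesssim\int_Q\big(b(x)+b(y)\big)\frac{ws}{r^2}|k|^2
 +\tau^{12}\int_{Q\cap\Sigma}\frac w{r^2}|k|^2.
\]
On $Q\setminus\Sigma$ we have $k=v$. By \eqref{sobolev}, this part of the first
integral is $\cO(\beta^2)\cE(v)$, and we fix $\beta$ so that it is absorbed.

Let $L$ be the value of $h$ at $|x|=1-2\delta$. By \eqref{hsize},
$L\leq(\frac12+3\delta)\tau+\sqrt\tau$. On $Q$ we have
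$w\lesssim(e^Lr)^{n-1/2}$, so \eqref{edge} gives
\[
 wr^{-2}|k|^2\lesssim e^{(n-1/2)L}\mu(\sqrt\tau)^2\,r^{1/2-n}
 \quad\text{on }Q\cap\Sigma.
\]
Since $r^{1/2-n}$ is locally integrable in each variable, we conclude that
\begin{equation}\label{bound}
 \cE(v)\lesssim\tau^{12}e^{(n-1/2)L}\mu(\sqrt\tau)^2.
\end{equation}

\smallskip
\emph{Step 3: growth of $\mu$.} Let $z\in O\setminus\Sigma$ satisfy $R\geq2R_0$.
Then $s\geq\frac12$ and $\sigma\approx r\gtrsim e^{-4\tau}$. On $Q_z$ we have
$k=v$ and $w/r^2\gtrsim1$. So \eqref{point} gives
$|k(z)|^2\lesssim e^{8n\tau}\cE(v)$. Together with \eqref{edge} and
\eqref{bound}, this shows that
\[
 \mu(\tau)\leq e^{C\tau}\mu(\sqrt\tau),\qquad\tau\geq\tau_0^2.
\]
By iteration, $\mu(\tau)\leq e^{2C\tau}\mu(\tau_0^2)$. Thus the factor
$\mu(\sqrt\tau)^2$ in \eqref{bound} is at most
$e^{4C\sqrt\tau}\mu(\tau_0^2)^2$.

\smallskip
\emph{Step 4: integrability.} Consider the shell
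\[
 D_\tau=\{1\leq|x|<1+\delta,\ e^{-\tau/4-1}<r\leq e^{-\tau/4}\}.
\]
There $h\geq(\frac12-\delta)\tau$. For large $\tau$, we therefore have $\chi=1$
and $R>R_0$ on $D_\tau$, and
\[
 w/r^2\gtrsim e^{(n-1/2)(1/2-\delta)\tau}e^{\tau/8}\,r^{n-2}.
\]
By \eqref{bound},
\[
 \int_{D_\tau}r^{n-2}|k|^2\lesssim
 \mu(\tau_0^2)^2\exp\big(-\tau/8+4n\delta\tau+C'\sqrt\tau\big).
\]
Since $4n\delta=1/25$, these bounds are summable over large $\tau\in4\mathbf N$.
On the rest of $O\cap\{|x|<1+\delta\}$, we use \eqref{known} in $O'$ and
continuity on the remaining relatively compact set.
\end{proof}

\section{Recovering the potentials}

\begin{proof}[End of the proof of Theorem \ref{thm:general}]
We keep the dilated coordinates, in which $|x_0|=1$, and show that the ball
$\omega=\{|x-x_0|<\delta\}$ is matched. Let $\chi$ be a cutoff supported in
$|y-x_0|<1/10$ and equal to $1$ for $|y-x_0|\leq1/20$. For
$f\in\mathcal C_0^\infty(U)$ put $u_j=G_jf$. We claim that
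\begin{equation}\label{transfer}
 u_1(x)=\int K(x,y)\,\cL_2(\chi u_2)(y)\,d\mathrm{vol}(y),\qquad x\in\omega,
\end{equation}
where the operator and the volume are the original ones. By \eqref{leibniz},
$\cL_2(\chi u_2)$ is an $L^{2n}$ function supported in $\supp d\chi$. So both
sides solve $\cL_1$ in $\omega$. For $|x|<1$ we have $K=FG_2$. Since
$S(\chi u_2)=0$, the right-hand side is then $F(x)u_2(x)=u_1(x)$. Unique
continuation proves the claim.

By Proposition \ref{prop:diag}, almost every $x\in\omega$ satisfies
\begin{equation}\label{limit}
 \lim_{\sigma\to0}\sigma^{n-2}\int_{\sigma\leq|y-x|\leq2\sigma}|K(x,y)|^2\,dy=0.
\end{equation}
Fix such a point. Since $K(x,\cdot)$ solves $\cL_2^t$ for $0<r<1/8$, we may
replace $\chi$ in \eqref{transfer} by a standard cutoff $\chi_\sigma$, equal to
$1$ for $|y-x|\leq\sigma$ and to $0$ for $|y-x|\geq2\sigma$. Suppose that
$u_2(x)=0$, and write $u_2=m_2v$ near $x$ as in \eqref{drift}. Then $v$ is
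$\mathcal C^1$ and vanishes at $x$. Therefore
\[
 \cL_2(\chi_\sigma u_2)=-m_2\big(2\nabla\chi_\sigma\cdot\nabla v
 +(\Delta\chi_\sigma-V\cdot\nabla\chi_\sigma)v\big)
\]
is $\cO(\sigma^{-1}+|V|)$, and its $L^2$ norm is $\cO(\sigma^{n/2-1})$. By
\eqref{transfer}, \eqref{limit} and the Cauchy--Schwarz inequality, $u_1(x)=0$.

So $\omega$ is matched. As it is connected and meets $W$, this contradicts
$x_0\notin W$. Hence $W=Z$. Lemma \ref{lem:gauge} now gives a continuous matrix
$F$ which satisfies \eqref{gauge} on $Z$ and equals $I$ outside $\bar\Omega$,
hence on $B\cap\p\Omega$. We have
\[
 d(\det F)=i\tr(A_2-A_1)\det F.
\]
By \eqref{morrey} applied to $F$ and to $\det F$, both $F$ and $F^{-1}$ are
bounded in $\Omega$. Thus $F\in W^{1,2n}(\Omega)$, and $F$ is invertible on
$\bar\Omega$.

If we add a ball to $B$, we obtain a second such matrix. The difference of the
two solves the first equation in \eqref{gauge} and tends to zero at a boundary
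point, so it vanishes in $\Omega$ by \eqref{morrey}. The added ball can be
centered at any point of $\Gamma$. Hence $F=I$ on $\Gamma$, and $q_1F=Fq_2$ on
$M\setminus(\p\Omega\setminus\Gamma)$.

Conversely, \eqref{gauge} implies
$\fa_{A_1,q_1}(Fu,v)=\fa_{A_2,q_2}(u,vF)$ whenever the traces of $u$ and $v$ are
supported in $\Gamma$. If $F|_\Gamma=I$, the map $u\mapsto Fu$ is thus a
bijection between the solutions with such traces, and it preserves the Cauchy
data.
\end{proof}

Theorem \ref{thm:main} is the case $N=1$, $M=\R^n$. There $dA_1=dA_2$ because
$F^{-1}dF$ is locally exact.

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\gamma_1,\gamma_2$ have the same local map on $\Gamma$. They are continuous
on $\bar\Omega$. By Brown's boundary determination \cite{Br}, for almost every
$x\in\p\Omega$ there are Dirichlet data, independent of the conductivity and with
supports shrinking to $x$, whose energies tend to $\gamma(x)$. Hence
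$\gamma_1=\gamma_2$ on $\Gamma$.

Put $m_j=\gamma_j^{1/2}$ and
$\langle q_j,\phi\rangle=-\int_\Omega\nabla m_j\cdot\nabla(\phi/m_j)$. These
potentials belong to the class of Theorem \ref{thm:general}, and
\[
 \fa_{0,q_j}(m_ju,m_jv)=\int_\Omega\gamma_j\nabla u\cdot\nabla v.
\]
So $\mathcal C^\Gamma_{0,q_1}=\mathcal C^\Gamma_{0,q_2}$, and the theorem gives
$q_1=q_2$ on $\tilde\Omega$. Taking $u=1$ shows that $\fa_{0,q_j}(m_j,v)=0$ for
all $v\in H^1(\Omega)$. Consequently $m_1-m_2$, extended by zero, solves
$\cL_{0,q_1}$ in $\tilde\Omega$. It vanishes by unique continuation.
\end{proof}

\end{document}
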